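\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{notation}[subsection]{Notation}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{subsection}
\def\CC{\mathbb C}\def\QQ{\mathbb Q}\def\ZZ{\mathbb Z}
\def\cO{\mathcal O}\def\cW{\mathcal W}\def\cK{\mathcal K}
\def\cN{\mathcal N}\def\cP{\mathcal P}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Frac}{Frac}

\begin{document}
\title{Monodromy of eigencurves and independence of Hecke eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the geometric analogue of Maeda's conjecture for the non-ordinary eigencurve of a residual representation that is reducible and very generic at $p\geq 11$ and has multiplicity one: its monodromy group over weight space is the full symmetric group of the infinite fibre. In arbitrary multiplicity, every fibre power of this curve has finitely many irreducible components. We deduce (a) algebraic independence of the Hecke eigenvalues of different $p$-adic families, and (b) linear independence of the Satake angles of classical eigenforms of bounded slope, for all but $O(K^\epsilon)$ weights $k\leq K$.
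\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Questions of monodromy}
Maeda's conjecture \cite{HM} says that the Galois group of $\QQ$ induces every permutation of the level one eigenforms of a given weight. When the weight varies $p$-adically, eigenforms become the sheets of the eigencurve of Coleman and Mazur \cite{CM}, a branched covering of weight space of infinite degree. The conjecture then has a geometric counterpart: \emph{does analytic continuation in the weight induce every permutation of the sheets?} Continuation preserves the residual Galois representation and ordinarity, so one fixes the former and discards the ordinary sheets.

Earlier work concerns the orbits of single sheets, that is, the irreducible components. Coleman and Mazur asked whether there are finitely many. Using the halo theorem of Liu--Wan--Xiao \cite{LWX}, Hattori and Newton \cite{HN} studied the components of finite degree. Liu--Truong--Xiao--Zhao \cite{LTXZ1,LTXZ2} proved the ghost conjecture of Bergdall--Pollack \cite{BP} in the very generic case. They deduced that there are finitely many components, and only one in multiplicity one. Wang \cite{Wa} has extended the finiteness to non-generic cases.

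In the language of monodromy, irreducibility is transitivity. We know of no earlier result on pairs of sheets, and have not seen the question above in print. In this paper we treat $r$-tuples of sheets for every $r$.

\subsection{Statement of main theorems}\label{S:setup}
Fix a prime $p\geq 11$, an integer $N$ prime to $p$, and embeddings of $\overline\QQ$ into $\CC$ and $\CC_p$. Let $\bar\rho$ be the mod $p$ Galois representation of an eigenform in $S_{k_0}(\Gamma_0(N))$. \emph{Throughout, we assume that $\bar\rho$ is absolutely irreducible, and reducible and very generic at $p$.} The last condition means that the characters of inertia at $p$ are $\omega^{a+b+1}$ and $\omega^b$ with $2\leq a\leq p-5$, where $\omega$ is the mod $p$ cyclotomic character. The \emph{multiplicity} of $\bar\rho$ is the integer $m\geq1$ such that
$$\dim S_k(\Gamma_0(Np))_{\bar\rho}=\frac{2mk}{p-1}+O(1)\qquad\text{for }k\equiv k_0\bmod (p-1).$$

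Let $\cW$ be the component of weight space containing $k_0$. We view it as the open unit Berkovich disc over $\CC_p$, with weight $k$ at $w_k=\exp(p(k-2))-1$. Let $X\to\cW$ be the positive slope part of the reduced $\bar\rho$-eigencurve, formed with $U_p$ and the $T_q$ for $q\nmid Np$. Write $a_p,a_q\in\cO(X)$ for their eigenvalues, and $X^r$ for the $r$-fold fibre product of $X$ over $\cW$.

As base point we take the Gauss point $\xi$ of the disc $v_p(w)\geq\frac12$. Let $\Omega$ be the geometric fibre of $X$ at $\xi$. Sorting its points by increasing slope $v_p(a_p)$ gives
$$\Omega=\Omega_1\sqcup\Omega_2\sqcup\cdots,\qquad 1\leq\#\Omega_n\leq m$$
(see Section~\ref{Sec:recollection}). We call $\Omega_n$ the $n$th \emph{band}. The \emph{monodromy group} $G\subseteq\Sym(\Omega)$ consists of the permutations $g$ such that $\underline x$ and $g\underline x$ lie on the same irreducible component of $X^r$, for all $r$ and all $\underline x\in\Omega^r$.

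\begin{theorem}[Geometric Maeda conjecture]\label{T:Maeda}
If $m=1$, then $G=\Sym(\Omega)$. Equivalently, for every $r$, exactly one irreducible component $X^{(r)}$ of $X^r$ is not contained in a diagonal $\{x_i=x_j\}$.
\end{theorem}

\begin{theorem}\label{T:finite}
For arbitrary $m$ and $r$, the group $G$ has at most $(mr)^r$ orbits on $\Omega^r$. In particular $X^r$ has at most $(mr)^r$ irreducible components.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item Theorem~\ref{T:Maeda} applies, for example, to $N=1$, $p=17$, and the representation of $\Delta$. Here $a=10$ and $\dim S_{12}=1$, and the local representation is nonsplit because there is no companion form in weight $6$.
\item The theorems are about analytic continuation. They do not imply Maeda's conjecture over $\QQ$ in any weight.
\item The hypotheses on $p$ and $\bar\rho$ enter only through Proposition~\ref{P:ghost}. We prove nothing for other $\bar\rho$.
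\end{enumerate}
\end{remark}

\subsection{Application A: algebraic independence of eigenvalues}
Let $\cK$ be the field of all meromorphic functions on $\cW$.

\begin{theorem}\label{T:algebraic}
\begin{enumerate}
\item If $x_1,\dots,x_r\in\Omega$ lie in different bands, then the eigenvalues $a_p(x_1),\dots,a_p(x_r)$ are algebraically independent over $\cK$.
\item If $m=1$ and $q\nmid N$ is a prime, then the $a_q(x)$ for $x\in\Omega$ are algebraically independent over $\cK$.
\end{enumerate}
\end{theorem}

\subsection{Application B: linear independence of Satake angles}
For an eigenform $f\in S_k(\Gamma_0(N))$ and a prime $q\nmid N$, write its $T_q$-eigenvalue as $2q^{(k-1)/2}\cos\theta_q(f)$ with $\theta_q(f)\in[0,\pi]$. Kowalski \cite{Ko} showed that large monodromy in a family of curves over a finite field makes the Frobenius angles of most members linearly independent. The following is a counterpart in which the weight is the parameter. Eigenforms with the same eigenvalues away from $N$ are identified.

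\begin{theorem}\label{T:angles}
Assume $m=1$. Fix $h,\epsilon>0$ and a finite set $\Sigma$ of primes not dividing $N$. Let $\mathcal F_k$ be the set of eigenforms $f\in S_k(\Gamma_0(N))$ that lift $\bar\rho$ and have $T_p$-slope in $(0,h]$. For all but $O(K^\epsilon)$ integers $k\leq K$, the numbers
$$\pi\quad\text{and}\quad\theta_q(f)\qquad(q\in\Sigma,\ f\in\mathcal F_k)$$
are linearly independent over $\QQ$.
\end{theorem}

\subsection{Overview of the proof}
We want to move one sheet while keeping the first $B$ bands among themselves. Those bands form a finite covering of the complement of finitely many discs in $\cW$, so we may use any monodromy that takes place outside these discs.

\textbf{Main input I: collision of slopes.} On the way to a classical weight, the slopes numbered $c-\ell+1$ to $c+\ell$ become equal, where $c$ depends on the weight and $\ell$ grows as one gets closer. The maximum principle forces monodromy to move the sheets of the two outer bands. This use of harmonicity is adapted from \cite[\S9]{LTXZ2}, which treats $\ell=1$ for factors defined over a whole disc.

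\textbf{Main input II: regular integers.} Collisions recur $p$-adically in $c$, so a collision of distant slopes may be accompanied by one involving the $B$th slope. We give a congruence condition on $\ell$ and $c-B$ that prevents this. It holds so often that, by letting $\ell$ be large, any sheet beyond the $(B+1)$st band can be moved both down and up.

These two inputs give Theorems~\ref{T:finite} and \ref{T:algebraic}(1). When $m=1$ they make $G$ transitive on subsets of each finite size, and a theorem of Cameron then gives transitivity on ordered tuples.

\subsection*{Roadmap of the paper}
Section~\ref{Sec:recollection} recalls what we need about slopes. Section~\ref{Sec:inputs} establishes the two inputs, and Section~\ref{Sec:proof} proves Theorems~\ref{T:Maeda} and \ref{T:finite}. The applications occupy Section~\ref{Sec:independence}.

\subsection{Notations}
We normalize $v_p(p)=1$, and $\log$ is the $p$-adic logarithm with $\log p=0$. Put $\Omega_{\leq n}=\Omega_1\cup\dots\cup\Omega_n$, with $\Omega_{\leq0}=\emptyset$. Functions evaluated on $\Omega$ take values in a fixed algebraic closure $\mathbb L$ of the completed residue field of $\xi$. A \emph{rigid point} is a $\CC_p$-point.

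\section{Recollection of the ghost theorem}\label{Sec:recollection}

Let $F(w,t)$ be the characteristic series of $U_p$ on the $\bar\rho$-part of overconvergent forms over $\cW$, with its ordinary factor removed. The curve $X$ is flat over $\cW$, and $(w,a_p^{-1})$ maps it finitely onto the zero locus of $F$. We only need to know where the Newton polygon of $F$ has its vertices.

\begin{proposition}[Liu--Truong--Xiao--Zhao]\label{P:ghost}
For each integer $c\geq1$ there are a point $z_c\in p\ZZ_p$, an integer $L_c$, and rational numbers $\delta_{c,1}\leq\dots\leq\delta_{c,L_c}$ with the properties below. For $|n-c|<L_c$, put
$$D(c,n)=\{w\in\cW\mid v_p(w-z_c)\geq\delta_{c,|n-c|+1}\},$$
and put $D(c,n)=\emptyset$ otherwise.
\begin{enumerate}
\item We have $v_p(z_c-z_{c'})=1+v_p(c-c')$, $\ c/2\leq L_c\leq c$, and $c-L_c\to\infty$.
\item We have $\delta_{c,\ell}>\ell$.
\item At a rigid point $w$, the Newton polygon of $F(w,-)$ has infinitely many vertices. Their abscissas are exactly the numbers $mn$, for $n\geq0$, such that $w\notin\bigcup_cD(c,n)$.
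\item If $\delta_{c,\ell}=\delta_{c,\ell+1}$, then $z_c\in D(c',c-\ell)$ for some $c'\neq c$.
\end{enumerate}
\end{proposition}

\begin{proof}
We translate from \cite{LTXZ1,LTXZ2}. By \cite[Theorem~1.3 and \S9]{LTXZ2}, the polygon of $F$ is that of the ghost series with its slope zero part deleted, dilated by $m$. The deleted part has length $n_0\in\{0,1\}$.

The ghost series is built from integers $d_k^{\rm Iw}$ and $d_k^{\rm ur}$, for $k$ in one class modulo $p-1$. By \cite[Corollary~4.4 and Proposition~4.7]{LTXZ1}, the integer $e=\frac12d_k^{\rm Iw}$ increases by $1$ when $k$ increases by $p-1$, takes all positive values, and satisfies
$$d_k^{\rm ur}=\Big\lceil\frac{e-s_1}{p+1}\Big\rceil+\Big\lceil\frac{e-s_2}{p+1}\Big\rceil .$$
Here $s_1,s_2$ are constants ($t_i-\delta_\varepsilon$ in \emph{loc.\ cit.}) with $0\leq s_1<s_2\leq p$ and $s_2\geq4$, and $s_1=0$ exactly when $n_0=1$. Hence $d_k^{\rm ur}=e$ if $e\leq n_0$, and $n_0\leq d_k^{\rm ur}\leq e/2$ if $e>n_0$. In the latter case put
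$$c=e-n_0,\qquad z_c=w_k,\qquad L_c=e-d_k^{\rm ur},\qquad\delta_{c,\ell}=\Delta_{k,\ell}-\Delta_{k,\ell-1},$$
where $\ell\mapsto\Delta_{k,\ell}$ is the convex function of \cite[Notation~5.1]{LTXZ1}. This gives (1). Part (2) follows from \cite[Corollary~5.10]{LTXZ1}, as restated in \cite[\S2]{LTXZ2}. Part (3) is \cite[Theorem~5.19(2)]{LTXZ1}, and part (4) is \cite[Proposition~5.26]{LTXZ1}.
\end{proof}

\begin{notation}
Put $V_n=\cW\setminus\bigcup_cD(c,n)$. Only finitely many discs are removed, and they lie in $\{v_p(w)\geq1\}$. So $V_n$ is a connected open set containing $\xi$. Note that $V_0=\cW$.
\end{notation}

\begin{lemma}\label{L:factor}
There is a monic $P_n\in\cO(V_n)[T]$ of degree $mn$, with invertible constant term, whose roots at each point are the $mn$ reciprocal zeros of $F$ of smallest valuation. The locus $X_{\leq n}=\{P_n(a_p)=0\}$ is open and closed in $X|_{V_n}$, and is finite and flat over $V_n$.
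\end{lemma}

\begin{proof}
Write $F=\sum f_it^i$ and $d=mn$. There is a vertex at $d$ if and only if $f_d\neq0$ and $|f_i^{j-d}f_j^{d-i}|<|f_d^{j-i}|$ for all $i<d<j$. This holds at the rigid points of $V_n$, hence at all its points by the maximum modulus principle on affinoids. So locally on $V_n$ a fixed rational number strictly separates the $d$th slope from the next. Weierstrass preparation gives $P_n$ locally, and the local factors glue by uniqueness. The rest follows because $X$ is finite over the zero locus of $F$ and flat over $\cW$.
\end{proof}

In particular, every slope of $F$ at $\xi$ has multiplicity $m$. So each band has between $1$ and $m$ points, and the fibre of $X_{\leq n}$ at $\xi$ is $\Omega_{\leq n}$.

\begin{lemma}\label{L:components}
\begin{enumerate}
\item Each tuple in $\Omega^r$ lies on a unique irreducible component of $X^r$, and each component contains such a tuple.
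\item If $g\in G$, a meromorphic function on $X^r$ vanishes at $\underline x\in\Omega^r$ if and only if it vanishes at $g\underline x$.
\item Let $U\subseteq V_n$ be a connected affinoid containing $\xi$. The absolute Galois group of $\Frac\cO(U)$ acts on $\Omega_{\leq n}$, and conjugate tuples lie on the same component of $X^r$.
\end{enumerate}
\end{lemma}

\begin{proof}
The space $X^r$ is a curve, flat over $\cW$. Two distinct components meet only in rigid points, and a nonzero meromorphic function on a component vanishes only at rigid points. This proves (2) and the uniqueness in (1).

Given a component, choose a rigid point $y$ that lies on no other. By Proposition~\ref{P:ghost}(3), $y$ lies in $(X_{\leq n})^r$ for some $n$. That space is open in $X^r$ and finite flat over the connected curve $V_n$, so each of its components meets the fibre at $\xi$. This proves (1).

For (3), let $R$ be the finite $\cO(U)$-algebra of functions on $X_{\leq n}|_U$. Then $\Omega_{\leq n}$ is the set of $\cO(U)$-algebra maps $R\to\mathbb L$. These take values in the algebraic closure of $\Frac\cO(U)$, which gives the action. Conjugate tuples define maps $R^{\otimes r}\to\mathbb L$ with the same kernel, so they lie on the same component.
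\end{proof}

\section{Two inputs: regular integers and local monodromy}\label{Sec:inputs}

\begin{definition}
An integer is \emph{irregular} if it equals $z+i$ for some integers $z\neq0$ and $i$ with $v_p(z)>|i|$. Otherwise it is \emph{regular}. Both properties are invariant under change of sign.
\end{definition}

\begin{lemma}\label{L:count}
The integers $0,1,\dots,p-1$ are regular. For $Y>0$, fewer than $Y/9$ integers in $[0,Y]$ are irregular.
\end{lemma}

\begin{proof}
Suppose that $z+i\in[0,Y]$ is as in the definition. Since $|z|\geq p^{|i|+1}$, we have $z>0$, $\ z+i\geq p$, and $|i|\leq z/p^2$. In particular $z\leq Yp^2/(p^2-1)$. Counting the possible $z$ for each $i$, we find at most
$$\frac Yp+2\sum_{i\geq1}\frac{Yp^2}{(p^2-1)p^{i+1}}=Y\Big(\frac1p+\frac{2p}{(p-1)(p^2-1)}\Big)\leq Y\Big(\frac1{11}+\frac{11}{600}\Big)<\frac Y9$$
irregular integers.
\end{proof}

\begin{lemma}\label{L:avoid}
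If $c-n$ is regular, then $z_c\notin D(c',n)$ for all $c'\neq c$.
\end{lemma}

\begin{proof}
If $z_c\in D(c',n)$, then Proposition~\ref{P:ghost}(1)(2) gives $1+v_p(c-c')>|c'-n|+1$. So $c-n=(c-c')+(c'-n)$ is irregular.
\end{proof}

The next proposition produces all the elements of $G$ that we use.

\begin{proposition}\label{P:local}
Let $1\leq\ell\leq L_c$, and assume that $\ell-1$ and $\ell$ are regular. Put
$$\cN=\{n\geq0\ :\ |n-c|\geq\ell\text{ and }n-c\text{ is regular}\}.$$
For each $x\in\Omega_{c-\ell+1}\cup\Omega_{c+\ell}$, there is $g\in G$ that preserves $\Omega_{\leq n}$ for every $n\in\cN$ and moves $x$ to a different band.
\end{proposition}

Since $c\pm\ell\in\cN$, the point $gx$ stays in the bands numbered $c-\ell+1$ to $c+\ell$. So $g$ raises $x$ if $x\in\Omega_{c-\ell+1}$, and lowers it if $x\in\Omega_{c+\ell}$.

\begin{proof}
Put $j=c-\ell+1$ if $x\in\Omega_{c-\ell+1}$, and $j=c+\ell-1$ if $x\in\Omega_{c+\ell}$. Let $\eta$ be the Gauss point of
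$$D=D(c,j)=\{v_p(w-z_c)\geq\delta_{c,\ell}\}.$$

\underline{\bf Step I}: \emph{$\eta$ lies in $V_n$ for all $n\in\cN$, and in no $D(c',j)$ with $c'\neq c$.}

A closed disc containing $\eta$ contains $z_c$. By Lemma~\ref{L:avoid}, $\eta$ therefore lies in no $D(c',n)$ with $c'\neq c$ and $n\in\cN\cup\{j\}$. Now suppose that $n\in\cN$ and $D(c,n)\neq\emptyset$, so that $\ell<L_c$. Since $\ell$ is regular, Lemma~\ref{L:avoid} and Proposition~\ref{P:ghost}(4) give $\delta_{c,\ell}<\delta_{c,\ell+1}\leq\delta_{c,|n-c|+1}$. Hence $\eta\notin D(c,n)$.

\medskip
\underline{\bf Step II}: \emph{a permutation of finitely many bands.}

Fix $M\in\cN$ with $M\geq c+\ell$. By Step I, both $\eta$ and $\xi$ belong to
$$\bigcap_{n\in\cN,\ n\leq M}V_n\ \setminus\ \bigcup_{c'\neq c}D(c',j),$$
which is $\cW$ with finitely many closed discs removed. Shrink $\cW$ and enlarge these discs slightly. We obtain a connected affinoid $U$ inside this set, and a connected open subset $U^\circ$ of $\cW$ with $\eta,\xi\in U^\circ\subseteq U$. The set $U\setminus D$ is connected, contains $\xi$, and lies in $V_j$.

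Put $Q=P_{c+\ell}/P_{c-\ell}\in\cO(U)[T]$. Let $H$ be the minimal polynomial of $a_p(x)$ over $\Frac\cO(U)$. It divides $Q$, and $\cO(U)$ is integrally closed. So $H\in\cO(U)[T]$ and $H(0)$ is a unit. We claim that some root of $H$ in $\mathbb L$ has valuation different from that of $a_p(x)$.

Suppose not, and consider the function
$$\psi=\frac{v_p(H(0))}{\deg H}-\frac{v_p(Q(0))}{\deg Q}$$
on $U$. It is the mean valuation of the roots of $H$ minus that of the roots of $Q$. We evaluate it at a rigid point $w\in U$.
\begin{itemize}
\item If $w\in D$, then $w\in D(c,n)$ whenever $|n-c|<\ell$. By Proposition~\ref{P:ghost}(3), all roots of $Q$ at $w$ have the same valuation. So $\psi(w)=0$.
\item If $w\notin D$ and $x\in\Omega_{c+\ell}$, we use that $H$ divides $P_{c+\ell}/P_j$ at $\xi$, hence over the connected set $U\setminus D$. The roots of $H$ at $w$ thus have the largest valuation among the roots of $Q$. As $mj$ is a vertex, some roots of $Q$ have smaller valuation. So $\psi(w)>0$.
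\item If $w\notin D$ and $x\in\Omega_{c-\ell+1}$, the same argument with $P_j/P_{c-\ell}$ gives $\psi(w)<0$.
\end{itemize}
Rigid points are dense, and $U^\circ$ contains rigid points both inside and outside $D$. So $\psi$ is nonconstant on $U^\circ$ and attains its minimum or its maximum there. But $\psi$ is harmonic on $U^\circ$, because $H(0)$ and $Q(0)$ are units. This contradicts the maximum principle \cite[Chapter~7]{BR}, and proves the claim.

By Lemma~\ref{L:components}(3), some Galois element over $\Frac\cO(U)$ now induces a permutation $g_M$ of $\Omega_{\leq M}$ that moves $x$ to another band and keeps every tuple on its component. It preserves $\Omega_{\leq n}$ for $n\in\cN$ with $n\leq M$, since $P_n$ has coefficients in $\cO(U)$.

\medskip
\underline{\bf Step III}: \emph{passage to the limit.}

The set $\cN$ is infinite by Lemma~\ref{L:count}, and each $\Omega_{\leq n}$ is finite. A diagonal argument gives a subsequence of the $g_M$ that is eventually constant on each $\Omega_{\leq n}$ with $n\in\cN$. Its limit $g$ is a permutation of $\Omega$. On any given tuple $g$ agrees with some $g_M$, so $g\in G$. It has the required properties.
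\end{proof}

\section{Proof of the main theorems}\label{Sec:proof}

\begin{proposition}\label{P:move}
Let $B\geq0$, and let $G_B\subseteq G$ be the stabilizer of the set $\Omega_{\leq B}$. Let $x\in\Omega_n$.
\begin{enumerate}
\item If $n\geq B+2$, some element of $G_B$ moves $x$ to a lower band.
\item If $n\geq B+1$, some element of $G_B$ moves $x$ to a higher band.
\end{enumerate}
Consequently every orbit of $G_B$ outside $\Omega_{\leq B}$ is infinite and meets $\Omega_{B+1}$.
\end{proposition}

\begin{proof}
We apply Proposition~\ref{P:local} with $c=n-\ell$ for (1), and with $c=n+\ell-1$ for (2). We must find $\ell\geq1$ such that
$$\ell\leq L_c,\qquad\ell\leq c-B,\qquad\text{and}\quad\ell-1,\ \ell,\ c-B\text{ are regular}.$$
The two inequalities hold if $c-B\geq2\ell$, because $L_c\geq c/2$. They also hold if $c-B\geq\ell=1$.

(1) Put $d=n-B\geq2$, so that $c-B=d-\ell$. If $d\leq p$, take $\ell=1$. Otherwise put $\Lambda=\lfloor d/3\rfloor$ and let $1\leq\ell\leq\Lambda$, so that $c-B\geq2\ell$. By Lemma~\ref{L:count}, regularity fails for fewer than $(2\Lambda+d)/9\leq\Lambda$ values of $\ell$.

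(2) Put $d=n-1-B\geq0$, so that $c-B=d+\ell$. If $d=0$, take $\ell=1$. Otherwise let $1\leq\ell\leq d$, so that $c-B\geq2\ell$. Regularity fails for fewer than $(2d+2d)/9<d$ values of $\ell$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:finite}}\label{S:finite}
We show that every orbit on $\Omega^r$ meets $(\Omega_{\leq r})^r$. Suppose that the entries $x_1,\dots,x_i$ of a tuple already lie in $\Omega_{\leq i}$. By Proposition~\ref{P:move}, an element of $G_i$ brings $x_{i+1}$ into $\Omega_{\leq i+1}$, and it keeps the first $i$ entries in $\Omega_{\leq i}$. The assertion follows by induction on $i$. Since $\#\Omega_{\leq r}\leq mr$, there are at most $(mr)^r$ orbits. Lemma~\ref{L:components}(1) gives the same bound for the components. \qed

\subsection{Proof of Theorem~\ref{T:Maeda}}
Now each band is a single point, and we identify $\Omega$ with $\{1,2,\dots\}$. By \S\ref{S:finite}, every subset of size $r$ can be moved to $\{1,\dots,r\}$.

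Cameron's theorem \cite{Ca} states the following. Suppose that a permutation group of an infinite set is transitive on the subsets of each finite size, but is not $r$-transitive for some $r$. Then it preserves a linear order, a betweenness relation, a circular order, or a separation relation.

In each of these four cases, the stabilizer of a five-element subset acts on it through a dihedral group of order $10$, which contains no transposition. On the other hand, apply Proposition~\ref{P:local} with $c=\ell=1$. Then $2,3,4,5\in\cN$, so some $g\in G$ exchanges $1$ and $2$ and fixes $3$, $4$ and $5$. Hence $G$ is $r$-transitive for every $r$.

Thus all $r$-tuples of distinct points of $\Omega$ lie on one component $X^{(r)}$. By Lemma~\ref{L:components}(1), every other component contains a tuple in $\Omega^r$ with two equal entries, and so lies in a diagonal. Finally, any permutation of $\Omega$ agrees on any given tuple with an element of $G$, so it belongs to $G$. \qed

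\section{Independence of Hecke eigenvalues}\label{Sec:independence}

\begin{lemma}\label{L:dichotomy}
Assume $m=1$. Let $\varphi$ be a meromorphic function on $X$, and write $\varphi_i$ for its pullback under the $i$th projection. If $\varphi_1\neq\varphi_2$ on $X^{(2)}$, then $\varphi_1,\dots,\varphi_r$ on $X^{(r)}$ are algebraically independent over $\cK$, for every $r$.
\end{lemma}

\begin{proof}
By Theorem~\ref{T:Maeda} and Lemma~\ref{L:components}(2), the values $\varphi(x)$ for $x\in\Omega$ are pairwise distinct. A relation would be a polynomial vanishing on all tuples of distinct elements of this infinite set. Such a polynomial is zero.
\end{proof}

\subsection{Proof of Theorem~\ref{T:algebraic}}
(1) We use induction on $r$. Order the points so that $x_r\in\Omega_{B+1}$ and the others lie in $\Omega_{\leq B}$. Suppose that $R\in\cK[T_1,\dots,T_r]$ vanishes at $(a_p(x_i))_i$. By Lemma~\ref{L:components}(2), it vanishes at $(a_p(gx_i))_i$ for all $g\in G_B$.

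As $g$ varies, $(gx_1,\dots,gx_{r-1})$ takes finitely many values, whereas $gx_r$ visits infinitely many bands by Proposition~\ref{P:move}. So for some $g$ the polynomial $R(a_p(gx_1),\dots,a_p(gx_{r-1}),T)$ has infinitely many roots, and is zero. By Lemma~\ref{L:components}(2) again, the coefficients of $R$ as a polynomial in $T_r$ vanish at $(a_p(x_i))_{i<r}$. By induction $R=0$.

(2) The case $q=p$ is contained in (1). For $q\neq p$ we apply Lemma~\ref{L:dichotomy} to $a_q$. If its two pullbacks agreed on $X^{(2)}$, they would agree at every point of $X^2$. For each $k\equiv k_0\bmod(p-1)$, the operator $T_q$ would then have a single eigenvalue on the positive slope part of $S_k(\Gamma_0(Np))_{\bar\rho}$. This part has dimension $2k/(p-1)+O(1)$, a positive proportion of $\dim S_k(\Gamma_0(Np))$. But the normalized eigenvalues of $T_q$ equidistribute, as $k\to\infty$, for a measure without atoms \cite[Th\'eor\`eme~1]{Se}. This is a contradiction. \qed

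\begin{notation}
From now on $m=1$, and $q\nmid N$ is a prime. The weight $\kappa=2+\log(1+w)/p$ is an \'etale coordinate on $\cW$, and a dash denotes $\partial=d/d\kappa$.

For $q\neq p$, let $d_q\in\cO(\cW)^\times$ interpolate $q^{k-1}$ for $k\equiv k_0\bmod(p-1)$, and let $\alpha$ denote a root of $T^2-a_qT+d_q$. For $q=p$, put $d_p=1$ and $\alpha=a_p$. In both cases $d_q'/d_q=\log q$. Put
$$u=\alpha'/\alpha\qquad\text{and}\qquad\varphi=u(\log q-u).$$
Changing the root $\alpha$ replaces $u$ by $\log q-u$. So $\varphi$ is a meromorphic function on $X$.

For $\kappa_0\in\ZZ_p$, let $\cP$ be the field of formal Puiseux series in $\kappa-\kappa_0$ over $\CC_p$. It is algebraically closed, and its field of constants is $\CC_p$. A \emph{branch} is a formal Puiseux section of $X\to\cW$ at the weight $w_{\kappa_0}$. There are infinitely many branches. By Theorem~\ref{T:Maeda}, any $r$ distinct branches define an embedding of the field of meromorphic functions on $X^{(r)}$ into $\cP$, compatible with $\partial$. For each branch $b$ we choose a value $\alpha(b)\in\cP$, and obtain $u(b)\in\cP$.
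\end{notation}

\begin{lemma}\label{L:differential}
Let $b_1,\dots,b_r$ be distinct branches. Let $E_1,\dots,E_r$ be linear differential operators whose coefficients in $\cP$ are algebraic over $\CC_p(\kappa)$. If $\sum_iE_i\,u(b_i)=0$, then every $E_i$ is zero.
\end{lemma}

\begin{proof}
We first show that the $u(b)$, for all branches $b$, are algebraically independent over $\cK$. Let $b\neq\tilde b$. If $\varphi(b)=\varphi(\tilde b)$, then $u(b)=u(\tilde b)$ or $u(b)+u(\tilde b)=\log q$. So $\alpha(b)/\alpha(\tilde b)$ or $\alpha(b)\alpha(\tilde b)/d_q$ is constant, against Theorem~\ref{T:algebraic}(2). Hence Lemma~\ref{L:dichotomy} applies to $\varphi$. The $\varphi(b)$ are therefore independent, and so are the $u(b)$.

Now suppose that $E_1\neq0$. Form the product of all the expressions $\sum_iE_i^\sigma\tilde u_i$, where $(E_i^\sigma)_i$ runs over the finitely many conjugates of $(E_i)_i$ over $\CC_p(\kappa)$, and $\tilde u_i$ runs over the two roots of $T(\log q-T)=\varphi_i$. By Galois invariance, this product is a meromorphic function on $X^{(r)}$. It vanishes on $(b_1,\dots,b_r)$, so it is zero.

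It follows that for every branch $b\notin\{b_2,\dots,b_r\}$, one factor vanishes on $(b,b_2,\dots,b_r)$. By the pigeonhole principle, infinitely many of the $u(b)$ solve one and the same equation $E_1^\sigma y=f$ with $f\in\cP$. Since $E_1^\sigma\neq0$, the solutions span a finite-dimensional space over $\CC_p$. This contradicts the first paragraph.
\end{proof}

\subsection{Two diophantine results}\label{S:tools}
We pass from families to single weights by counting integer points, in the manner of Pila and Zannier \cite{PZ}. We use the following results.
\begin{enumerate}
\item (Loxton--van der Poorten \cite[Theorem~3]{LP}.) Suppose that $n$ nonzero algebraic numbers are multiplicatively dependent, lie in a field of degree $d$, and have logarithmic heights at most $A\geq1$. Then they satisfy a nontrivial relation with exponents bounded by $(2dA)^{O_n(1)}$.
\item (Cluckers--Comte--Loeser \cite[\S4]{CCL}.) A \emph{block} in $\QQ_p^n$ is a point, or a smooth subanalytic set of pure dimension $d>0$ contained in a smooth semialgebraic set of dimension $d$. Let $S\subseteq\ZZ_p^n$ be subanalytic, and let $\epsilon>0$. Then there is a subanalytic family of blocks contained in $S$ such that the integer points of $S$ of height at most $Y$ are covered by $O(Y^\epsilon)$ members of the family.
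\end{enumerate}

\subsection{Proof of Theorem~\ref{T:angles}}
\underline{\bf Step I}: \emph{reduction to one prime.} The algebraic number $\exp(2i\theta_q(f))$ is a unit away from $q$, and all its conjugates have absolute value $1$. A linear relation says that a product $\prod_{q\in\Sigma}\gamma_q$ is a root of unity, where $\gamma_q$ is a monomial in these numbers for the prime $q$. Each $\gamma_q$ is then a unit, hence a root of unity by Kronecker's theorem. So we may take $\Sigma=\{q\}$.

\medskip
\underline{\bf Step II}: \emph{a subanalytic set.} For $r\geq1$, let $S_r\subseteq\ZZ_p^{r+2}$ be the set of $(\kappa,e_0,\dots,e_r)$ with $(e_1,\dots,e_r)\neq0$ such that
\begin{equation}\label{E:log}
e_0\log q+\sum_{i=1}^re_i\log\alpha(y_i)=0
\end{equation}
for some distinct points $y_1,\dots,y_r\in X$ of weight $w_\kappa$ and slope at most $h$, and some choice of the $\alpha(y_i)$.

The part of $X$ with $v_p(w)\geq1$ and slope at most $h$ is an affinoid, once we enlarge $h$ to an integer. It is defined over a finite extension of $\QQ_p$, and its fibres over weight space have bounded degree. So only finitely many $r$ occur, and all the $y_i$ and $\alpha(y_i)$ are defined over one finite extension of $\QQ_p$. The $\alpha(y_i)$ range over a compact set on which $\log$ is locally analytic. Hence $S_r$ is a projection of a subanalytic set, and is subanalytic.

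Let $k$ be an exceptional weight with $2h+1<k\leq K$. The $p$-stabilizations of smaller slope of the forms in $\mathcal F_k$ give distinct points $y_1,\dots,y_r$, and $q,\alpha(y_1),\dots,\alpha(y_r)$ are multiplicatively dependent. Each of these numbers has degree $O(k)$ and logarithmic height $O(k)$. By \S\ref{S:tools}(1), $k$ is the first coordinate of an integer point of $S_r$ of height at most $K^{O(1)}$.

\medskip
\underline{\bf Step III}: \emph{$\kappa$ takes finitely many values on each block in $S_r$.} If $d\kappa$ vanishes on the block, then $\kappa$ is locally constant there. Its image is countable and subanalytic, hence finite.

Otherwise the block contains an arc $\kappa\mapsto(\kappa,e_0(\kappa),\dots,e_r(\kappa))$ near some $\kappa_0\in\ZZ_p$, where the $e_i$ are analytic and algebraic over $\QQ_p(\kappa)$. Move $\kappa_0$ slightly to avoid ramification. Then the nearby points of slope at most $h$, with their values of $\alpha$, lie on finitely many analytic sections over a disc around $\kappa_0$. One choice of sections satisfies \eqref{E:log} along a sequence tending to $\kappa_0$, and hence identically. So for some distinct branches $b_i$,
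$$e_0\log q+\sum_{i=1}^re_i\log\alpha(b_i)=0\qquad\text{in }\CC_p[[\kappa-\kappa_0]].$$

The Wronskian of a basis of the span of $e_0,\dots,e_r$ gives a monic differential operator $E$ with algebraic coefficients, of some order $s\geq1$, that kills every $e_i$. Apply $E$ to the last identity. By the Leibniz rule the undifferentiated logarithms disappear, and we obtain
$$\sum_{i=1}^rE_i\,u(b_i)=0,\qquad E_i=e_i\,\partial^{s-1}+\text{terms of lower order}.$$
Lemma~\ref{L:differential} gives $e_1=\dots=e_r=0$, which contradicts the definition of $S_r$.

\medskip
\underline{\bf Step IV}: \emph{counting.} In a subanalytic family of finite sets the cardinalities are bounded. So $\kappa$ takes a bounded number of values on each block of the family in \S\ref{S:tools}(2). By Step II, there are $O(K^{C\epsilon})$ exceptional weights $k\leq K$, with $C$ independent of $\epsilon$. Since $\epsilon$ is arbitrary, the theorem follows. \qed

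\end{document}
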